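# Regularity of perimeter minimizers in contact sub-Riemannian three-manifolds without a Lipschitz hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Barbieri and Citti proved that Euclidean Lipschitz vanishing viscosity minimal intrinsic graphs in three-dimensional contact structures have Hölder continuous intrinsic derivatives of all orders. For perimeter minimizers we remove the Lipschitz hypothesis. Every minimizer has locally finite Euclidean perimeter and is ruled at almost every point. Every minimizing intrinsic $C^1$ graph is foliated by smooth horizontal curves and is locally Euclidean Lipschitz, together with all its intrinsic derivatives. This regularity is optimal.

## 1. Introduction

### Setting

On an open set $\Omega\subset\mathbb R^3$, let $X_1,X_2$ be a smooth frame of the distribution spanned by $A=\partial_x+z\partial_y$ and $\partial_z$. Write $X_1\wedge X_2=\lambda A\wedge\partial_z$, with $\lambda>0$. The perimeter $P(E;\cdot)$ is the total variation of
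$$(X_11_E,X_21_E)=-\nu_E\,P(E;\cdot),$$
and $\partial E$ denotes its support. Divergences refer to Lebesgue measure. Every contact sub-Riemannian three-manifold with a smooth volume is locally of this form: use Darboux coordinates and absorb the volume density into the frame. The Heisenberg group $\mathbb H^1$ is the case $X_1=A$, $X_2=\partial_z$.

A set $E$ of locally finite perimeter is a *minimizer* if $P(E;U)\le P(F;U)$ whenever $F\triangle E\Subset U\Subset\Omega$.

For $\vartheta\in S^1$ put
$$e=\cos\vartheta\,X_1+\sin\vartheta\,X_2,\qquad \nu=-\sin\vartheta\,X_1+\cos\vartheta\,X_2,$$
$$k=-\sin\vartheta\operatorname{div}X_1+\cos\vartheta\operatorname{div}X_2 .$$
A *line* is the projection to $\Omega$ of an integral curve of the field $G=e+k\,\partial_\vartheta$ on $\Omega\times S^1$. A smooth noncharacteristic surface with horizontal normal $\nu$ has mean curvature $k-e\vartheta$, so it is minimal exactly when it is ruled by lines. In $\mathbb H^1$ these are the horizontal straight lines.

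Let $\Omega=\omega\times(z_1,z_2)$, and for $u:\omega\to(z_1,z_2)$ put $X_u=\partial_x+u\partial_y$. We call $u$ *intrinsically $C^1$* if $u$ and the distribution $X_uu:=u_x+(u^2/2)_y$ are continuous. Such graphs are the local models of intrinsic regular surfaces [ASV]. They can be Euclidean fractals.

### Previous results

Capogna, Citti and Manfredini [CCM], in $\mathbb H^1$, and Barbieri and Citti [BC], in general structures, studied Euclidean Lipschitz vanishing viscosity solutions. They proved that $X_u^nu\in C^\alpha_{\rm loc}$ for all $n$ and all $\alpha<1$, and deduced a foliation.

Regularity of characteristic curves is also known for stationary surfaces that are Euclidean $C^1$ [CHY, GR] or Euclidean Lipschitz [Ga, GiR, NS]. The weakest hypothesis I know for intrinsic graphs is that of Nicolussi Golo, Serra Cassano and Vedovato [NSV]. Working in $\mathbb H^1$, they assume $u\in W^{1,q}_{\rm loc}$ with $q>4$ and $\exp(\kappa|u_y|)\in L^1_{\rm loc}$ for some $\kappa>0$. They state as an open question whether an area-minimizing entire intrinsic $C^1$ graph is ruled. Young [Y] proved that ruled entire minimizing graphs are vertical planes.

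Without any regularity assumption, Chen, Kao and Lien [CKL] recently identified the isoperimetric regions of $\mathbb H^1$. Their estimates are global ones, on closed surfaces.

### New results

**Theorem A.** *Let $E$ be any minimizer in $\Omega$.*

1. *$E$ has locally finite Euclidean perimeter. Moreover $|D1_E|=\Theta\,P(E;\cdot)$, with $\Theta\in L^p_{\rm loc}(P(E;\cdot))$ for every $p<2$.*
2. *$P(E;\cdot)$-almost every point is an interior point of an arc of a line contained in $\partial E$.*

**Theorem B.** *Let $u$ be intrinsically $C^1$, and let $E=\{z<u\}$ be a minimizer. Then the graph of $u$ is foliated by lines, and $X_u^nu$ is locally Euclidean Lipschitz for every $n\ge0$.*

Thus the Lipschitz hypothesis of [BC] becomes a conclusion, and the exponent $\alpha=1$ is reached. Theorem B answers the question of [NSV], locally and in every contact structure.

By [NS], a locally Lipschitz $u:\mathbb R^2\to\mathbb R$ with zero first variation and nonnegative second variation of the $\mathbb H^1$ area has the form $ax+b$. Hence:

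**Corollary C.** *An entire intrinsic $C^1$ graph in $\mathbb H^1$ that bounds a minimizer is a vertical plane.*

In [BC] the frame is $\partial_{x_3}$, $\sigma^1\partial_{x_1}+\sigma^2\partial_{x_2}$. Where $\sigma^1\neq0$, our coordinates are $(x_1,x_2,\sigma^2/\sigma^1)$, and Theorem B transfers directly. For the Lipschitz solutions of [BC], minimizing or not, $\alpha=1$ already follows from their foliation. Indeed $u$ is affine along a Lipschitz flow, so its derivative along that flow is a difference quotient with fixed step. The substance of Theorem B is that no Euclidean regularity is assumed.

### Sharpness

The following examples are in $\mathbb H^1$.

* **The range $p<2$ is optimal, and continuity of $X_uu$ cannot be weakened to boundedness.** The graph of $u=\operatorname{sgn}(y)|y|^{1/2}$ is minimizing [MSV]. It has $X_uu=\frac12\operatorname{sgn}y$ and $u_y\notin L^2_{\rm loc}$.
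* **Lipschitz cannot be improved to $C^1$.** For $|x|<\frac12$, let $u$ be the slope of the foliation $y=\tau+|\tau|(x+x^2/2)$. The divergence-free unit field $((1+x)\partial_z-zA)/\sqrt{(1+x)^2+z^2}$ calibrates its graph, and $u(0,y)=X_uu(0,y)=|y|$.
* **Minimality cannot be weakened to stationarity** (compare [NS]). The slope $u$ of the foliation $6y=x^3-(x-\tau)^3$ is intrinsically $C^1$ and stationary, with $X_uu=\tau$. It is not locally Lipschitz.

### Sources of the method

Selecting a minimizer by penalized Riemannian problems, and using contact variations on the approximations, are ideas that also appear in [CKL]. Testing stability with the length of a vector of normal speeds is in the spirit of Sternberg and Zumbrun [SZ]. The comparison with a translate in §5.2 is inspired by Cinti, Serra and Valdinoci [CSV]. The instability in §5.3 is the one used in [BSV].

## 2. A uniform estimate for Riemannian approximations

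Let $T=\lambda\partial_y$. For $0<\epsilon\le1$, let $\langle\cdot,\cdot\rangle$ be the metric with orthonormal frame $(Y_1,Y_2,Y_3)=(X_1,X_2,\epsilon T)$. Let $P_\epsilon(F;\cdot)$ be the total variation of $(Y_i1_F)_{i\le3}$. This is a Riemannian perimeter with a smooth weight, and $P\le P_\epsilon$.

Fix a minimizer $E$ and balls $B\Subset B'\Subset\Omega$ with $P(E;\partial B')=0$.

**Lemma 2.1.** *There are $\epsilon_j\to0$, smooth functions $h_j\to0$ in $C^2$, and sets $F_j\to E$ in $L^1(B')$ such that $P_{\epsilon_j}(F_j;B')\to P(E;B')$ and $F_j$ minimizes $P_{\epsilon_j}(F)-\int_Fh_j$ under perturbations compactly supported in $B$.*

*Proof.* All sets are taken inside $B'$. Mollification, Friedrichs' commutator lemma and the coarea formula give sets $E^n\to E$ of finite Euclidean perimeter with $P(E^n;B')\to P(E;B')$. Choose $M_n\to\infty$ and $\varepsilon_n\to0$ with
$$M_n|E^n\triangle E|\to0,\qquad \varepsilon_n|T1_{E^n}|(B')\to0.$$

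Fix $j$. Take $\tilde h\in C_c^\infty(B')$ with $\|\tilde h-(2\cdot1_E-1)\|_{L^1(B')}\le1/j$. Let $h_j$ be a positive multiple of $\tilde h$ with $\|h_j\|_{C^2}\le1/j$. Let $F^n$ minimize
$$P_{\varepsilon_n}(F;B')-\int_Fh_j+M_n|(F\triangle E)\setminus B|,$$
and compare $F^n$ with $E^n$. Sets of bounded horizontal perimeter are precompact in $L^1_{\rm loc}$ [GN], so a subsequence converges to a set $F$ equal to $E$ outside $B$. Minimality of $E$ and lower semicontinuity give
$$P(E;B')\le\liminf_nP_{\varepsilon_n}(F^n;B')\le\limsup_nP_{\varepsilon_n}(F^n;B')\le P(E;B')+\int(1_F-1_E)h_j .$$
In particular $\int(1_F-1_E)\tilde h\ge0$, which forces $|F\triangle E|\le1/j$. Take $F_j=F^n$ and $\epsilon_j=\varepsilon_n$ with $n=n(j)$ large. ∎

We drop the index $j$. Constants in this section do not depend on it.

By classical regularity theory in dimension three, $\Sigma=\partial F\cap B$ is a smooth surface. Its outer unit normal $N$ satisfies $\operatorname{div}N=h$. The second variation of the functional, along a compactly supported flow with normal speed $\psi$, is
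$$Q(\psi)=\int_\Sigma(|\nabla\psi|^2-q\psi^2)\,dP_\epsilon\ \ge0 .$$
We will not need the form of the smooth potential $q$.

Write $N=\cos\beta\,\nu+\sin\beta\,\epsilon T$ with $|\beta|\le\pi/2$, and set
$$w=\frac{\sin\beta}{\epsilon},\qquad R=\sqrt{1+w^2},\qquad V=\cos\beta\,e,\qquad \mu=\lambda^{-1}P_\epsilon(F;\cdot).$$
Both $w$ and $V$ are smooth on $\Sigma$. The characteristic set $\{\cos\beta=0\}$ is $\mu$-null. Off this set, $\vartheta$ and $\beta$ are smooth, and $e$ and $f=-\sin\beta\,\nu+\cos\beta\,\epsilon T$ form an orthonormal tangent frame.

The coefficients of $N$ in the frame $(Y_i)$ have differential $-\cos\beta\,e\,d\vartheta+f\,d\beta$. So $\operatorname{div}N=h$ reads
$$\cos\beta\,(k-e\vartheta)+f\beta+\epsilon\sin\beta\operatorname{div}T=h. \tag{2.1}$$

For $\phi\in C_c^\infty(B)$ consider the contact field
$$Z_\phi=\phi\,\partial_y+(A\phi)\partial_z-\phi_zA=\lambda^{-1}\big(\phi T+(X_1\phi)X_2-(X_2\phi)X_1\big).$$
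Its flow preserves the horizontal distribution, and $\operatorname{div}Z_\phi=2\phi_y$. Its normal speed is
$$W_\phi=\lambda^{-1}(\phi w+V\phi).$$
The divergence theorem gives $\int(\phi w+V\phi)\,d\mu=2\int_F\phi_y=2\int\phi w\,d\mu$. Hence
$$\int V\phi\,d\mu=\int w\phi\,d\mu\qquad\text{for all }\phi\in C^1_c(\Sigma). \tag{2.2}$$

**Proposition 2.2.** *Let*
$$D=1+\frac{|\epsilon^{-1}e\beta-w^2|+|\epsilon^{-1}f\beta|}{R}.$$
*For $B_0\Subset B$ and $1\le p<2$ we have $\int_{B_0}(D^2+R^p)\,d\mu\le C(B_0,p)$.*

*Proof.* **Contact variations have bounded cost.** Let $\Phi_t$ be the flow of $Z_\phi$, let $J_t$ be its Jacobian, and write $\Phi_t^*Y_i=\sum_la_{il}(t)Y_l$. Then
$$P_\epsilon(\Phi_tF;B)=\int_\Sigma J_t\,|a(t)N|\,dP_\epsilon. \tag{2.3}$$
Only $a_{13}$ and $a_{23}$ could contain a factor $1/\epsilon$, and they vanish because $\Phi_t$ is contact. So $a(t)$ and its first two $t$-derivatives are bounded uniformly in $\epsilon$, and $a(0)$ is the identity. The second derivative of $\int_{\Phi_tF}h$ is also bounded. Therefore $Q(W_\phi)\le C(\phi)$.

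**The bound on $D$.** Take $\zeta\in C_c^\infty(B)$ equal to $1$ near $\overline{B_0}$, and put $W=(W_\zeta,W_{\zeta x},W_{\zeta z})$. In the inequality $Q(|W|)\ge0$, the potential term is the sum of the potential terms of the three components. Thus
$$\int\big(|\nabla W|^2-|\nabla|W||^2\big)\,dP_\epsilon\le Q(W_\zeta)+Q(W_{\zeta x})+Q(W_{\zeta z})\le C. \tag{2.4}$$
The integrand is nonnegative. Where $W\ne0$, it equals $\sum_{\xi\in\{e,f\}}\operatorname{dist}(\xi W,\mathbb RW)^2$.

Let $\pi=(x,z)$, and define the linear map
$$M(b_0,b_1,b_2)=(b_0,\ b_0\pi+b_1\,e\pi+b_2\,\nu\pi).$$
Both $M$ and $M^{-1}$ are uniformly bounded. On $B_0$ we have $\lambda W=M(w,\cos\beta,0)\neq 0$. Since $T\pi=0$, differentiation gives
$$M^{-1}e(\lambda W)=(ew,\ w+e(\cos\beta),\ *)+O(1),$$
$$M^{-1}f(\lambda W)=(fw,\ f(\cos\beta),\ *)+O(1).$$
Discard the third components, which does not increase distances. Note that $\cos\beta\,dw-w\,d(\cos\beta)=d\beta/\epsilon$ and $|(w,\cos\beta)|\le R$. So the two displayed pairs have distance at least $|\epsilon^{-1}e\beta-w^2|/R$ and $|\epsilon^{-1}f\beta|/R$, respectively, from the line $\mathbb R(w,\cos\beta)$. Now (2.4) bounds $\int_{B_0}D^2d\mu$.

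**The bound on $R$.** We have $Vw=\cos^2\beta\,\epsilon^{-1}e\beta\le w^2+DR$. The function $b(w)=wR^{p-2}$ satisfies $0<b'\le R^{p-2}$ and
$$wb-w^2b'=(2-p)w^4R^{p-4}\ge(2-p)(R^p-2).$$
Apply (2.2) to $\varphi\,b(w)$, with $0\le\varphi\in C^1_c(\Sigma)$. This gives
$$(2-p)\int\varphi R^p\,d\mu\le\int wR^{p-2}\,V\varphi\,d\mu+3\int\varphi DR^{p-1}d\mu. \tag{2.5}$$
For $\varphi=\zeta^2$, the right side is at most $C(\int\zeta^2R^{2p-2}d\mu)^{1/2}$, by the bound on $D$ over $\operatorname{spt}\zeta$. Since $2p-2\le p$, the claim follows. ∎

## 3. Proof of Theorem A

Let $\vartheta_E$ be the angle for which $\nu=\nu_E$. Let $m$ be the image of $\lambda^{-1}P(E;\cdot)$ in $\Omega\times S^1$ under $(\mathrm{id},\vartheta_E)$. Fix a cutoff $0\le\eta\le1$ in $C_c^\infty(-1,1)$, equal to $1$ near $0$. Let $m^j$ be the image of $\eta(\beta)\mu_j$ under $(\mathrm{id},\vartheta)$.

By Lemma 2.1, the vector measures $N\,P_{\epsilon_j}(F_j;\cdot)$ converge weakly on $B'$ to $(\nu_E,0)P(E;\cdot)$, and their masses converge. Reshetnyak's continuity theorem [AFP, Theorem 2.39] gives $m^j\rightharpoonup m$ on $B\times S^1$.

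By Proposition 2.2, along a subsequence,
$$w\,m^j\rightharpoonup w_E\,m,\qquad \frac{w\cos\beta}R\,m^j\rightharpoonup b_E\,m,\qquad D\,m^j\rightharpoonup D_E\,m .$$
Here $w_E\in L^p_{\rm loc}(m)$ for all $p<2$, $|b_E|\le1$, and $D_E\in L^2_{\rm loc}(m)$.

Since $\epsilon R\le\sqrt2$, we have $\epsilon R^2\le C\epsilon^{1/2}R^{3/2}$. Therefore
$$\int_{B_0}\epsilon\,(R^2+D^2)\,d\mu_j\to0\qquad\text{for }B_0\Subset B. \tag{3.1}$$
Now $\partial_y1_{F_j}=-w\mu_j$ and $|w|(1-\eta(\beta))\le C\epsilon R^2$. In the limit,
$$\partial_y1_E=-w_E\,\lambda^{-1}P(E;\cdot). \tag{3.2}$$
Since $X_1,X_2,\partial_y$ form a frame of $\mathbb R^3$, this proves part 1.

For $\varphi\in C_c^\infty(B\times S^1)$, the function $\varphi_j=\eta(\beta)\varphi(\cdot,\vartheta)$ is smooth on $\Sigma_j$. By (2.1) and the definition of $D$,
$$|V\varphi_j-\eta(\beta)\cos\beta\;G\varphi|\le C(|h_j|+\epsilon DR+\epsilon R^2).$$
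The left side tends to zero in $L^1(\mu_j)$, by (3.1). Insert $\varphi_j$ into (2.2), and into (2.5) with $p=1$. In the limit,
$$\int G\varphi\,dm=\int\varphi\,w_E\,dm, \tag{3.3}$$
$$\int\varphi\,|w_E|\,dm\le\int b_E\,G\varphi\,dm+3\int\varphi\,D_E\,dm\qquad(\varphi\ge0). \tag{3.4}$$

Take local coordinates $(t,a)\in\mathbb R\times\mathbb R^3$ in which $G=\partial_t$, and disintegrate $m=\int m_a\,d\sigma(a)$. Testing (3.3) with products gives $\partial_tm_a=-w_Em_a$ for $\sigma$-a.e. $a$. So $m_a$ has a density that is an absolutely continuous function of $t$. For a.e. $a$, the open set where this density is positive carries $m_a$ and lies in $\operatorname{spt}m$. Since $\operatorname{spt}m$ projects into $\partial E$, part 2 follows. ∎

## 4. Proof of Theorem B: the foliation

Let $u$ be as in Theorem B and put $g=X_uu$. We must show that the arcs given by Theorem A do not end, and that they pass through every point.

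### 4.1. Graph coordinates

By Theorem A, $u\in BV_{\rm loc}$. Since $u$ is continuous, the chain rule shows that $A1_E$, $-\partial_z1_E$ and $\partial_y1_E$ are the lifts to the graph of $g\,dxdy$, $dxdy$ and $D_yu$. Hence $P(E;\cdot)$ is the lift of $L(x,y,u,g)\,dxdy$, where
$$L(x,y,z,r)=\lambda\,|A+r\partial_z|$$
and the norm is the horizontal one. Note that $L_{rr}>0$. By (3.2), $u\in W^{1,p}_{\rm loc}$ for $p<2$.

On the half circle where $e=(\lambda/L)(A+r\partial_z)$, use $r$ as a coordinate in place of $\vartheta$. Then
$$\hat G:=\frac L\lambda\,G=\partial_x+z\partial_y+r\partial_z+K\partial_r$$
for a smooth function $K(x,y,z,r)$. The integral curves of $\hat G$ are the lifts $(x,y,y',y'')$ of the solutions of
$$y'''=K(x,y,y',y''). \tag{4.1}$$

Let $S=\{(x,y,u,g)\}\subset\Omega\times\mathbb R$. Let $m_0=(\lambda/L)m$, which is the lift of $dxdy$ to $S$. Define distributions $m_1,m_2,m_3$ by
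$$\langle m_{i+1},\varphi\rangle=-\langle m_i,\hat G\varphi\rangle.$$
By (3.2) and (3.3), $m_1=u_y\,m_0$.

Locally, a difference $d$ of two solutions of (4.1) satisfies
$$|d'''|\le C(|d|+|d'|+|d''|). \tag{4.2}$$
On a short interval $I'$, every function satisfying (4.2) obeys
$$\sup_{I'}|d^{(i)}|\le C\,|I'|^{-i-1}\int_{I'}|d|,\qquad i=0,1,2. \tag{4.3}$$
To see this, rescale $I'$ to unit length. Then $d$ differs in $C^2$ from its quadratic Taylor polynomial by at most $C|I'|\,\|d\|_{C^2}$, and all norms on quadratic polynomials are equivalent.

### 4.2. The distribution $m_2$ is a Radon measure

Around a point of $S$ take a small flow box $I\times\mathcal A$ for $\hat G$. Its coordinates are $(x,a)$, where $a$ labels the solution $y_a$ of (4.1). As in §3, $m_0=\rho_a(x)\,dx\,d\sigma(a)$, with $\rho_a$ absolutely continuous and $\rho_a'=u_y\rho_a$. We need to bound the mass of $\rho_a''$.

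*Claim.* For a.e. $a$, on each component $I'$ of $\{\rho_a>0\}$,
$$|\rho_a''|\le C|I'|^{-3}\int_{I'}\rho_a. \tag{4.4}$$

First fix a closed interval $I'\subset I$ with rational endpoints. Let $\mathcal A'$ be the set of $a$ whose integral curve lies in $S$ over $I'$. Since $S$ is a graph over the $(x,y)$-plane, the curves $y_a$ with $a\in\mathcal A'$ are disjoint over $I'$, and hence ordered. For compact $\mathcal B\subset\mathcal A'$, the definition of $m_0$ gives
$$\int_{\mathcal B}\rho_a(x)\,d\sigma(a)=\big|\{y_a(x):a\in\mathcal B\}\big|\qquad\text{for a.e. }x\in I'.$$

The compact set on the right has countably many gaps, each bounded by the same two curves for all $x$. Remove the first $n$ gaps from the band between the lowest and the highest curve. The remaining width $d_n(x)$ is a finite sum of nonnegative differences of solutions. By (4.3), $|d_n''|\le C|I'|^{-3}\int_{I'}d_n$.

As $n\to\infty$, $d_n$ decreases to $\int_{\mathcal B}\rho_a\,d\sigma$, which therefore satisfies the same bound in distributions. Since $\mathcal B$ is arbitrary, (4.4) holds on $I'$ for a.e. $a\in\mathcal A'$. Exhausting each component of $\{\rho_a>0\}$ by rational intervals proves the claim.

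By (4.4) and interpolation, $|\rho_a'|\le C|I'|^{-2}\int_{I'}\rho_a$ on a component $I'$. So the mass of $(\rho_a1_{I'})''$ in $I$, including the atoms at the endpoints, is at most $C|I'|^{-2}\int_{I'}\rho_a$.

Suppose both endpoints of $I'$ lie in $I$. Disintegrate (3.4) and test it with piecewise linear approximations of $1_{I'}$. The term containing $b_E$ disappears in the limit, because $\rho_a$ vanishes at the endpoints. We obtain
$$2\max_{I'}\rho_a\le\int_{I'}|\rho_a'|\le C\int_{I'}D_E\,\rho_a\le C\Big(|I'|\max_{I'}\rho_a\int_{I'}D_E^2\,\rho_a\Big)^{1/2}.$$
Hence
$$|I'|^{-2}\int_{I'}\rho_a\le|I'|^{-1}\max_{I'}\rho_a\le C\int_{I'}D_E^2\,\rho_a.$$

Any other component that meets the middle half of $I$ has length at least $|I|/4$. Summing over components, the mass of $\rho_a''$ in the middle half is at most $C\int_I(1+D_E^2)\rho_a$. This is $\sigma$-integrable, so $m_2$ is a Radon measure.

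### 4.3. The set $S$ is invariant under $\hat G$

The measure $m_2$ is supported on $S$. Its projection to $\omega$ is $\partial_x(u_y)+\partial_y(uu_y)=\partial_yg$. So $\partial_yg$ is a measure, and $m_2$ is its lift to $S$.

For a.e. $x$, the functions $u(x,\cdot)$ and $g(x,\cdot)$ are therefore continuous and locally BV. For a test function $\varphi$, the chain rule for $y\mapsto\varphi(x,y,u,g)$ has no jump term, and it gives
$$\langle m_0,\varphi_y\rangle+\langle m_1,\varphi_z\rangle+\langle m_2,\varphi_r\rangle=0.$$
Replace $\varphi$ by $\hat G\varphi$, and use
$$[\partial_y,\hat G]=K_y\partial_r,\qquad[\partial_z,\hat G]=\partial_y+K_z\partial_r,\qquad[\partial_r,\hat G]=\partial_z+K_r\partial_r.$$
The terms in $\varphi_y$ and $\varphi_z$ cancel, leaving
$$\partial_r\,(m_3-K_ym_0-K_zm_1-K_rm_2)=0.$$
The distribution in parentheses is supported on $S$, which contains no segment in the $r$-direction. Hence it vanishes.

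In a flow box, $(m_0,m_1,m_2)$ thus solves a linear system of ordinary differential equations in $x$ with smooth coefficients. Multiplying by the inverse of a fundamental matrix gives a distribution independent of $x$. So the support of $(m_0,m_1,m_2)$, which is $S$, is a union of integral curves of $\hat G$. This proves the foliation.

## 5. Proof of Theorem B: Lipschitz regularity

### 5.1. Lagrangian coordinates

Work near a point of $\omega$. Over a short interval $I$ centred at its $x$-coordinate, write the nearby leaves as $y=\chi(x,\tau)$, with label $\tau=\int_I\chi\,dx$ in an open interval $J$. Then $\chi$ is strictly increasing in $\tau$, and $u=\chi'$, $g=\chi''$. Primes denote $\partial_x$ at fixed $\tau$.

Let $I_0=\frac12I$ and $I_1=\frac14I$ be concentric with $I$. Let $J_1\Subset J$ be an open interval containing the label of our point. Let $U_0,U_1\subset\omega$ be the images of $I_0\times J$ and $I_1\times J_1$.

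By (4.2) and (4.3), $\tau\mapsto\chi(\cdot,\tau)$ is Lipschitz into $C^3(\bar I)$. It is differentiable a.e., since it depends smoothly on its initial data. Put $\rho=\partial_\tau\chi$.

Let $\varrho$ be either $\rho(\cdot,\tau)$ or a difference quotient of $\chi$ in $\tau$. Then $\varrho\ge0$, $\int_I\varrho=1$, and $\varrho$ satisfies (4.2). Consequently $\|\varrho\|_{C^3}\le C$, and for some $c_0>0$,
$$(\varrho')^2\le C\varrho\quad\text{on }I_0,\qquad\qquad \varrho''\ge c_0\quad\text{on }I_0\cap\{\varrho\le c_0\}. \tag{5.1}$$
The first bound is the usual one for nonnegative $C^2$ functions. For the second, Gronwall's lemma gives $\varrho+|\varrho'|+|\varrho''|\ge c$. Where $\varrho$ is small we thus have $|\varrho''|\ge c/2$, and a negative sign would make $\varrho$ negative nearby.

In particular, the zeros of $\rho(\cdot,\tau)$ in $I_0$ are isolated. On $U_0$ we have
$$dxdy=\rho\,dxd\tau,\qquad u_y=\rho'/\rho,\qquad g_y=\rho''/\rho,\qquad X_ug=K(x,y,u,g). \tag{5.2}$$
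So $u\in W^{1,2}(U_0)$ and $g\in W^{1,1}(U_0)$. Our goal is a positive lower bound for $\rho$.

For a continuous $\tilde u\in W^{1,2}(U_0)$, the perimeter of the subgraph over $U_0$ is
$$\mathcal F(\tilde u)=\iint L(x,y,\tilde u,X_{\tilde u}\tilde u)\,dxdy.$$
Put $\Lambda_{\tilde u}\psi=X_{\tilde u}\psi+\tilde u_y\psi$. Replacing $\tilde u$ by $\tilde u+t\psi$ changes $X_{\tilde u}\tilde u$ by $t\Lambda_{\tilde u}\psi+t^2\psi\psi_y$. So the first variation has density
$$\mathcal E_{\tilde u}(\psi)=L_z\psi+L_r\Lambda_{\tilde u}\psi.$$

At $u$ the first variation vanishes, and the second variation $\mathcal Q(\psi)$ is nonnegative for $\psi\in C_c^\infty(U_0)$. Integrate its term $2L_r\psi\psi_y$ by parts and use (5.2). This gives $\mathcal Q=\int\mathcal Q_\tau\,d\tau$, where
$$\mathcal Q_\tau(\psi)=\int\Big[L_{rr}\Big(\frac{((\rho\psi)')^2}{\rho}-\rho''\psi^2\Big)+2L_{rz}\psi(\rho\psi)'+\big((L_{zz}-L_{ry})\rho-L_{rz}\rho'\big)\psi^2\Big]dx .$$
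By (5.1),
$$|\mathcal Q_\tau(\psi)|\le C\int(\rho\,\psi'^2+\psi^2)\,dx. \tag{5.3}$$

We may also use test functions $\psi\in C_c^\infty(I_0\times J)$. As a function of $(x,y)$, such a $\psi$ is continuous, and so is $X_u\psi=\psi'$. Its mollifications $\psi_n$ in $(x,y)$ converge uniformly. For a $W^{1,2}$ vector field and a bounded function, the mollification commutator tends to zero in $L^2_{\rm loc}$ [DL, Lemma II.1]. Hence $X_u\psi_n\to X_u\psi$ in $L^2$, and $\mathcal Q(\psi_n)\to\mathcal Q(\psi)$.

Taking products of a function of $x$ and a function of $\tau$, we conclude that
$$\mathcal Q_\tau\ge0\quad\text{on }C^1_c(I_0),\ \text{for a.e. }\tau. \tag{5.4}$$

### 5.2. The density $\rho$ has no zeros

Stability alone does not exclude double zeros of $\rho$. To exclude them we use a competitor with a corner.

**Lemma 5.1.** *The set $\mathcal N$ of those $\tau\in J_1$ for which $\rho(\cdot,\tau)$ vanishes somewhere in $I_1$ is null.*

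*Proof.* For $\tau\in\mathcal N$, choose such a zero $x_0(\tau)$ measurably. Let $0\le\psi\in C_c^\infty(U_1)$. The constants $c,C$ below do not depend on $\psi$ or $t$.

**Step 1: the competitor.** Take $\phi(x,y)\in C_c^\infty(U_0)$ equal to $-1$ near $\overline{U_1}$. The flow of $Z_\phi$ maps $z$-lines to $z$-lines. It carries the graph of $u$ to the graph of a function $u_t$. For small $t>0$ we have $u_t(x,y)=u(x,y+t)$ on $U_1$. Put $g_t=X_{u_t}u_t$.

As in (2.3), $\mathcal F(u_t)$ is smooth in $t$. It is minimal at $t=0$, so $\mathcal F(u_t)\le\mathcal F(u)+Ct^2$. Let $\bar u=\max(u,u_t)$. We have
$$\mathcal F(\bar u)+\mathcal F(\min(u,u_t))=\mathcal F(u)+\mathcal F(u_t),$$
so minimality gives $\mathcal F(\bar u)\le\mathcal F(u)+Ct^2$.

As $t\to0$, $\bar u\to u$ uniformly and in $W^{1,2}(U_1)$. The derivatives $L_r,L_{rr},L_{rz}$ are bounded, and $L_{zz}$ grows at most linearly in $r$. Taylor's formula therefore yields
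$$\mathcal F(u)\le\mathcal F(\bar u+t\psi)\le\mathcal F(u)+Ct^2+t\iint\mathcal E_{\bar u}(\psi)+\tfrac12t^2\big(\mathcal Q(\psi)+o(1)\big). \tag{5.5}$$

**Step 2: the first variation at the corner.** After integration by parts, the first variation at $\tilde u=u$ or $\tilde u=u_t$ is given by a fixed smooth function of $(x,y,\tilde u,X_{\tilde u}\tilde u,X_{\tilde u}^2\tilde u)$. This expression vanishes for $u$, so it is $O(t)$ for the translate. Thus
$$\iint\mathcal E_u(\varphi)=0,\qquad\Big|\iint\mathcal E_{u_t}(\varphi)\Big|\le Ct\iint|\varphi|$$
for all $\varphi\in W^{1,2}$ with compact support in $U_1$.

Put $v=u_t-u$ and $H=\min(v_+/\delta,1)$. Use $\varphi=(1-H)\psi$ in the first relation and $\varphi=H\psi$ in the second. With $\xi=L_r(x,y,u,g)$ and $\xi_t=L_r(x,y,u_t,g_t)$, we get
$$-\iint\big[(1-H)\mathcal E_u(\psi)+H\mathcal E_{u_t}(\psi)\big]\ge\frac1\delta\iint_{\{0<v<\delta\}}\psi\,(\xi_tX_{u_t}v-\xi X_uv)-Ct\iint\psi .$$
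Here $X_{u_t}v=g_t-g-v\,u_y$ and $X_uv=g_t-g-v\,\partial_yu_t$. Also
$$(\xi_t-\xi)(g_t-g)\ge c(g_t-g)^2-C|v|.$$
All terms with a factor $v$ disappear as $\delta\to0$, by dominated convergence. Hence
$$-\iint\mathcal E_{\bar u}(\psi)\ge c\,\liminf_{\delta\to0}\frac1\delta\iint_{\{0<v<\delta\}}\psi\,(g_t-g)^2\,dxdy-Ct\iint\psi. \tag{5.6}$$

Suppose $v$ vanishes at the point $(x,\tau)$. Let $\hat\tau>\tau$ label the leaf through $(x,\chi(x,\tau)+t)$. Then $d=\chi(\cdot,\hat\tau)-\chi(\cdot,\tau)$ satisfies
$$d(x)=t,\qquad d'(x)=0,\qquad d''(x)=g_t-g.$$
By (5.1) for difference quotients, two points with the same $x$-coordinate, on leaves $\tau_1$ and $\tau_2$, satisfy
$$|u(x,y_1)-u(x,y_2)|^2\le C\,|\tau_1-\tau_2|\,|y_1-y_2|. \tag{5.7}$$
So along the leaf $\tau$, near $x$, we have $v=d'+o(|d-t|^{1/2})$. Thus $v$ is differentiable along the leaf at $x$, with derivative $d''(x)$. By Fatou's lemma, the lower limit in (5.6) is at least
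$$\kappa_t:=\int\sum_{x:\,v(x,\tau)=0}\psi\,\rho\,|d''(x)|\;d\tau .$$
Together with (5.5) and (5.3), this gives
$$\limsup_{t\to0}\frac{\kappa_t}{t}\le C\Big(1+\iint(\rho\,\psi'^2+\psi^2)\,dxd\tau\Big). \tag{5.8}$$

**Step 3: zeros of $\rho$ force a corner of size $t$.** We show that
$$\liminf_{t\to0}\frac{\kappa_t}t\ge c\int_{\mathcal N}\psi(x_0(\bar\tau),\bar\tau)\,d\bar\tau. \tag{5.9}$$

Call a zero of $v$ *good* if $d''(x)\ge c_0(\hat\tau-\tau)$. By Fubini's theorem, $\kappa_t\ge c_0\int\ell_t(\bar\tau)\,d\bar\tau$, where
$$\ell_t(\bar\tau)=\int\sum_{\substack{\text{good zeros }(x,\tau)\\ \tau<\bar\tau<\hat\tau}}\psi\,\rho\;d\tau.$$
By Fatou's lemma, it suffices to prove $\liminf\ell_t(\bar\tau)/t\ge c\,\psi(x_0(\bar\tau),\bar\tau)$ for each $\bar\tau\in\mathcal N$. Shift the labels so that $\bar\tau=0$.

Choose a small closed interval $I_*$ centred at $x_0(0)$ on which $\rho(\cdot,0)<c_0$. For $\tau\le0\le\hat\tau$, put $\Delta=\hat\tau-\tau$ and $d=\chi(\cdot,\hat\tau)-\chi(\cdot,\tau)$. As $\Delta\to0$, $d/\Delta\to\rho(\cdot,0)$ in $C^2$. So for small $\Delta>0$, (5.1) gives $d''\ge c_0\Delta$ on $I_*$. Moreover, the minimum point $x^*$ of $d$ on $I_*$ is interior and tends to $x_0(0)$.

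The minimum value is continuous in $(\tau,\hat\tau)$ and vanishes at $(0,0)$. It is strictly increasing in $\hat\tau$ and strictly decreasing in $\tau$. For small $t$, its level set $\{d(x^*)=t\}$ is therefore an arc from a point $(\tau_-,0)$ to a point $(0,\tau_+)$, along which both labels strictly increase. The arc shrinks to $(0,0)$ as $t\to0$, and each of its points gives a good zero $(x^*,\tau)$.

It remains to prove that
$$\Gamma:=\int_{\tau_-}^0\rho(x^*,\tau)\,d\tau\ \ge\ ct.$$

Parametrize the arc by $s=\tau+\hat\tau$, and let dots denote $d/ds$. Both labels are $1$-Lipschitz in $s$, and $x^*$ is Lipschitz. Differentiating $d(x^*)=t$ and $d'(x^*)=0$ gives, for a.e. $s$,
$$\gamma:=\rho(x^*,\tau)\,\dot\tau=\rho(x^*,\hat\tau)\,\dot{\hat\tau},\qquad d''(x^*)\,\dot x^*=\rho'(x^*,\tau)\,\dot\tau-\rho'(x^*,\hat\tau)\,\dot{\hat\tau}.$$
A product is read as zero when its dotted factor vanishes. Thus $\Gamma=\int\gamma\,ds$, and (5.1) gives $\Delta\,|\dot x^*|\le C\sqrt\gamma$.

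The function $Y(s)=\chi(x^*,\hat\tau)-\chi(x^*,0)$ takes values in $[0,t]$ and runs from $0$ to $t$. Its derivative is $\dot Y=\gamma+\theta\,\dot x^*$, where
$$\theta=\chi'(x^*,\hat\tau)-\chi'(x^*,0)=\chi'(x^*,\tau)-\chi'(x^*,0).$$
Applying (5.7) to both expressions gives $\theta^2\le Ct\min(|\tau|,\hat\tau)$.

Let $\Delta_0$ be the common value of $\hat\tau$ and $|\tau|$ at $s=0$. By monotonicity, $\min(|\tau|,\hat\tau)\le\Delta_0$ and $\Delta\ge\max(\Delta_0,|s|)$. Hence $\int\theta^2\Delta^{-2}ds\le Ct$. By Cauchy–Schwarz,
$$t=\int\dot Y\,ds\le\Gamma+C\sqrt{t\,\Gamma}.$$
So $\Gamma\ge ct$, with $c$ independent of $\bar\tau$. This proves (5.9).

**Step 4: double zeros have no capacity.** By (5.8) and (5.9),
$$\int_{\mathcal N}\psi(x_0(\tau),\tau)\,d\tau\le C\Big(1+\iint(\rho\,\psi'^2+\psi^2)\,dxd\tau\Big).$$
The approximation in §5.1 extends this to all $0\le\psi\in C_c^\infty(I_1\times J_1)$.

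Let $\mathcal N'\subset\mathcal N$ be a compact set on which $x_0$ is continuous. Let $0\le\varphi\in C_c^\infty(-1,1)$ with $\varphi(0)=1$. After mollification in $\tau$, the inequality applies, for small $\delta$, to
$$\psi=\delta^{-1/2}\,1_{\mathcal N'}(\tau)\,\varphi\big((x-x_0(\tau))/\delta\big).$$
Since $\rho\le C(x-x_0(\tau))^2$, the right side stays bounded as $\delta\to0$. The left side equals $\delta^{-1/2}|\mathcal N'|$. So $|\mathcal N'|=0$, and Lusin's theorem gives $|\mathcal N|=0$. ∎

### 5.3. A uniform lower bound

We claim that $\rho(\cdot,\tau)\ge c$ on $\frac12I_1$, uniformly over those $\tau\in J_1\setminus\mathcal N$ for which (5.4) holds.

Suppose not. By (5.1), there are such functions $\rho_n$ with local minimum points $x_n$, in a fixed compact subset of $I_1$, such that
$$0<\rho_n(x_n)\to0,\qquad\rho_n''(x_n)\ge c_0.$$
Put $\delta_n^2=2\rho_n(x_n)/\rho_n''(x_n)$. The $C^3$ bound gives
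$$\frac{\rho_n(x_n+\delta_ns)}{\rho_n(x_n)}\to1+s^2\quad\text{in }C^2_{\rm loc}(\mathbb R).$$

Test (5.4) with $\varphi((x-x_n)/\delta_n)$, where $\varphi\in C_c^\infty(\mathbb R)$. The term of $\mathcal Q_\tau$ containing $L_{rr}$ is of order $\delta_n$, and the others are $O(\delta_n^2)$. In the limit,
$$0\le\int\Big(\frac{(((1+s^2)\varphi)')^2}{1+s^2}-2\varphi^2\Big)ds=\int\Big((1+s^2)\varphi'^2-\frac{4\varphi^2}{1+s^2}\Big)ds.$$
With $s=\tan\alpha$, the last integral is $\int_{-\pi/2}^{\pi/2}(\varphi_\alpha^2-4\varphi^2)\,d\alpha$. It is negative for some $\varphi$, because the first Dirichlet eigenvalue of this interval is $1$. This contradiction proves the claim.

By Lemma 5.1 and (5.2), $u_y$ and $g_y$ are bounded near our point. So are $u_x=g-uu_y$ and $g_x=K-ug_y$. Thus $u$ and $g$ are locally Lipschitz. Finally,
$$X_u^nu=(\hat G^nz)(x,y,u,g)$$
is a smooth function of $(x,y,u,g)$, so it is locally Lipschitz for every $n$. Theorem B is proved. ∎
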